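\documentclass[12pt]{amsart}

\usepackage{fullpage,amsmath,amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
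\numberwithin{equation}{section}

\title{Matrix ultraproducts and the von Neumann algebras of $\mathrm{SL}_n(\mathbb Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for large $n$ every representation of $\SL_n(\bbZ)$ in a tracial
ultraproduct of matrix algebras is an ultraproduct of representations of finite
quotients. We deduce that the group factor of $\PSL_n(\bbZ)$ has trivial fundamental
group, is prime, and is not isomorphic to the group factor of $\SL_3(\bbZ)$.
\end{abstract}

\maketitle

\section{Introduction}

Farah, Hart and Sherman \cite{FHS} set up a logic for the study of ultraproducts of
operator algebras, and closed their paper by asking whether all tracial ultraproducts of
matrix algebras have the same theory. They do not (\cite{AT}, \cite{AG}): these algebras
have enough definable sets to remember a great deal about the matrices they were built
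from. In this paper we apply definability to the separable factors that sit inside
matrix ultraproducts. For large $n$ we find all embeddings of the group factor
$L(\PSL_n(\bbZ))$, and by counting them we answer questions about this factor in which
ultraproducts are not mentioned.

The basic result is a lifting theorem (Theorem~\ref{T.lift}). There is $n_0$ such that
for $n\geq n_0$ every homomorphism from $\SL_n(\bbZ)$ into the unitary group of
$\prod_{\cU}M_{d_\nu}(\bbC)$ is induced by genuine representations, with finite image,
of dimensions $(1+o(1))d_\nu$. In the terminology of \cite{BL}, which is unrelated to
model-theoretic stability, $\SL_n(\bbZ)$ is \emph{flexibly Hilbert--Schmidt stable}.
It follows that the group factor remembers the asymptotics of the dimensions of the
irreducible representations of the group. Our main application
(Theorem~\ref{T.main}) is that for all sufficiently large $n$:
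\begin{enumerate}
\item $L(\PSL_n(\bbZ))$ is not isomorphic to $L(\SL_3(\bbZ))$, nor to any amplification
of it;
\item the fundamental group of $L(\PSL_n(\bbZ))$ is trivial;
\item $L(\PSL_n(\bbZ))$ is not a tensor product of two II$_1$ factors.
\end{enumerate}
For (1) we also prove that $\sum1/\dim\sigma$, taken over the finite-dimensional
irreducible unitary representations of $\SL_n(\bbZ)$, converges for large $n$
(Theorem~\ref{T.growth}).

Connes proved that these factors have countable fundamental group \cite{Co80}, and the
problems of computing this group and of telling the factors apart go back to him (see
\cite[Chapter~5, Appendix~B]{Co94}). Cowling and Haagerup distinguished the factors of
lattices in $\mathrm{Sp}(n,1)$ for different $n$ \cite{CH}. Specially constructed
property~(T) groups are known whose factors have trivial fundamental group \cite{CDHK}
or determine the group \cite{CIOS}. Those methods do not apply to $\SL_n(\bbZ)$. To our
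knowledge no two of the factors $L(\PSL_n(\bbZ))$, $n\geq3$, were known to be
nonisomorphic, and neither (2) nor (3) was known for any $n\geq3$. On the lifting side,
Becker and Lubotzky showed that some change of dimension has to be allowed \cite{BL}.
Flexible stability of such groups appears as an unproved hypothesis in \cite{BB} and
\cite{Dog}; the permutation version from \cite{BB} is our Corollary~\ref{C.perm}.

The proof depends on one recent result, the theorem of Alekseev, Liu and Thom that
commutants of property~(T) groups in matrix ultraproducts are internal \cite{ALT}. It
places each elementary matrix in an ultraproduct of finite-dimensional abelian algebras.
Inside this algebra we find a discrete group that is a definable set, by adapting the
self-correction of linear functions due to Blum, Luby and Rubinfeld \cite{BLR}. Such a
group is an ultraproduct of finite groups; a similar passage from clusters of approximate
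solutions to a finite group was used by Kun and Thom \cite{KT}. The representation then
extends to elementary matrices with nonstandard entries, and bounded generation
(cf.\ \cite{BOT}) reduces the problem to one about finite groups. The idea of counting
matrix models of a factor is Voiculescu's; see \cite{JS} for its use with property~(T).

We now fix terminology. The letter $\cU$ denotes a nonprincipal ultrafilter on $\bbN$,
and limits in the index $\nu$ are along $\cU$ unless we say otherwise. Traces $\tau$ are
normalized, $\|a\|_2=\tau(a^*a)^{1/2}$, and $E_B$ is the trace-preserving conditional
expectation onto $B$. A \emph{matrix ultraproduct} is a tracial ultraproduct
$\cM=\prod_{\cU}M_{d_\nu}(\bbC)$, where $d_\nu$ may be bounded. When $d'_\nu/d_\nu\to1$
we identify the two ultraproducts by means of upper left corners. A subalgebra is
\emph{internal} if it is the ultraproduct $[B_\nu]$ of unital *-subalgebras. Its relative
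commutant, its center and the expectation onto it are then computed coordinatewise
(see \cite[Lemma~2.1]{AT}).

A \emph{representation} of a group in $\cM$ is a homomorphism into the unitary group
$U(\cM)$. It is \emph{irreducible} if its relative commutant is $\bbC$. It \emph{lifts}
if it is induced by homomorphisms into $U(d'_\nu)$ with finite image, where
$d'_\nu\geq d_\nu$ and $d'_\nu/d_\nu\to1$. We write $e_{ij}\in\SL_n(\bbZ)$ for the
elementary matrices and $\cR$ for the hyperfinite II$_1$ factor. For property~(T) we
refer to \cite{BHV}.

\section{Ultraproduct toolbox}

This section contains the two outside results on which the lifting theorem rests,
each followed by the consequence of it that we need.

\subsection{Irreducible pieces}
If $\pi$ is a representation of a property~(T) group $\Lambda$ in $\cM$, with relative
commutant $B$, then there are a finite $S\subseteq\Lambda$ and a constant $L$ with
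\begin{equation}\label{E.gap}
\|a-E_B(a)\|_2^2\leq L\sum_{s\in S}\|a\pi(s)-\pi(s)a\|_2^2\qquad(a\in\cM).
\end{equation}
The following therefore applies to $B$.

\begin{theorem}[{\cite[Theorem~B]{ALT}}]\label{T.ALT}
In a matrix ultraproduct, the relative commutant of a finite set of unitaries satisfying
an inequality of the form \eqref{E.gap} is internal.
\end{theorem}

\begin{lemma}\label{L.pieces}
A representation $\pi$ of a property~(T) group $\Lambda$ in $\cM$ is induced by block
diagonal maps $\pi_\nu=\bigoplus_{p\in\cP_\nu}\pi_{\nu,p}\colon\Lambda\to U(d_\nu)$,
where $\cP_\nu$ is a partition of $1$ into projections, with the following property.
There are $\cG_\nu\subseteq\cP_\nu$ such that $\sum_{p\in\cG_\nu}\tau(p)\to1$ and, for
every choice of $p_\nu\in\cG_\nu$, the maps $\pi_{\nu,p_\nu}$ induce an irreducible
representation of $\Lambda$.
\end{lemma}

\begin{proof}
Write $B=[B_\nu]$, choose $\pi_\nu$ with values in $B_\nu'$, and let $\cP_\nu$ consist of
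minimal projections of $B_\nu$. Using the normalized trace of the block $p$, consider
the quantities $\|\pi_{\nu,p}(gh)-\pi_{\nu,p}(g)\pi_{\nu,p}(h)\|_2^2$, for
$g,h\in\Lambda$, and
\[
\max_{\|a\|\leq1}\Bigl(\|a-\tau(a)\|_2^2
 -L\sum_{s\in S}\|a\pi_{\nu,p}(s)-\pi_{\nu,p}(s)a\|_2^2\Bigr).
\]
Each lies in $[0,4]$, and its mean with weights $\tau(p)$ tends to $0$. For the last one,
apply \eqref{E.gap} to the direct sum of maximizers and note that $E_{B_\nu}$ restricts to
the normalized trace on each block. Add up these countably many quantities with positive
summable coefficients. If the sum has mean $\e_\nu$, let $\cG_\nu$ consist of the blocks
on which it is at most $\sqrt{\e_\nu}$.
\end{proof}

We shall use the lemma as follows. If some numerical error tends to $0$ for every sequence
that induces an irreducible representation, then it tends to $0$ uniformly on $\cG_\nu$,
since we can choose the worst block for each $\nu$.

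\subsection{Periodic homomorphisms}

\begin{theorem}[Gowers--Hatami \cite{GH}]\label{T.GH}
Let $Q_\nu$ be finite groups and let $f_\nu\colon Q_\nu\to U(d_\nu)$ satisfy
$\max_{g,h}\|f_\nu(gh)-f_\nu(g)f_\nu(h)\|_2\to0$. Then there are representations
$\rho_\nu\colon Q_\nu\to U(d'_\nu)$ with $d'_\nu\geq d_\nu$, $d'_\nu/d_\nu\to1$ and
$\max_g\|\rho_\nu(g)-f_\nu(g)\oplus0\|_2\to0$.
\end{theorem}

Let $\bbZ^*$ be the ultrapower of the ring $\bbZ$.

\begin{definition}
A homomorphism $u\colon(\bbZ^*)^r\to U(\cM)$ is \textbf{periodic} if it is induced by
maps $u_\nu\colon\bbZ^r\to U(d_\nu)$, each of which factors through a finite quotient
of $\bbZ^r$.
\end{definition}

Periodicity is preserved by unitary conjugation, by precomposition with multiplication by
an element of $\bbZ^*$, and by pointwise products of homomorphisms with commuting ranges.

\begin{lemma}\label{L.unique}
Let $u,u'\colon(\bbZ^*)^2\to U(\cM)$ be periodic homomorphisms that agree on $\bbZ^2$.
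Suppose that for each $s\in\{e_{12},e_{21}\}\subseteq\SL_2(\bbZ)$ there is a unitary $w$
such that $wu(v)w^*=u(sv)$ and $wu'(v)w^*=u'(sv)$ for all $v\in(\bbZ^*)^2$.
Then $u=u'$.
\end{lemma}

\begin{proof}
By Theorem~\ref{T.GH} we may assume that $u_\nu$ and $u'_\nu$ are representations of
the same group $(\bbZ/q_\nu\bbZ)^2$, in the same dimension. Let $\bbZ^2$ act on
$L^2(M_{d_\nu}(\bbC))$ by $v\cdot\xi=u_\nu(v)\xi u'_\nu(v)^*$. For a character
$\chi\in\bbT^2$ let $P_\chi$ be the projection onto the $\chi$-eigenspace, and put
$f_\nu(\chi)=\|P_\chi1\|_2$. Thus $f_\nu$ is a unit vector in $\ell^2(\bbT^2)$, a space on
which $\bbZ^2\rtimes\SL_2(\bbZ)$ acts by multiplications and permutations. As $u$ and
$u'$ agree on $\bbZ^2$, these vectors are asymptotically fixed by each element of $\bbZ^2$.

Fix $s$ and represent $w$ by unitaries $w_\nu$. The hypothesis includes nonstandard $v$,
so it holds in the coordinates with an error tending to $0$ uniformly in $v$. Hence the
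average $a_\nu$ of $u_\nu(sv)w_\nu u_\nu(v)^*$ over $v\in(\bbZ/q_\nu\bbZ)^2$ is a
contraction that also represents $w$, and $u_\nu(sv)a_\nu=a_\nu u_\nu(v)$. Define
$a'_\nu$ in the same way from $u'_\nu$. The contraction $T\xi=a_\nu\xi a_\nu'^*$ satisfies
$P_\chi T=TP_{\chi\circ s}$, and $\|1-T1\|_2\to0$. Therefore
\[
f_\nu(\chi)\leq f_\nu(\chi\circ s)+\|P_\chi(1-T1)\|_2 .
\]
Multiplying by $f_\nu(\chi)$ and summing shows that $f_\nu$ is asymptotically fixed by $s$.

The pair $(\bbZ^2\rtimes\SL_2(\bbZ),\bbZ^2)$ has relative property~(T), so the distance
from $f_\nu$ to the $\bbZ^2$-invariant vectors tends to $0$. These vectors are supported at
the trivial character, and we conclude that $\max_v\|u_\nu(v)u'_\nu(v)^*-1\|_2\to0$.
\end{proof}

\section{Definability}

The goal of this section is Proposition~\ref{P.column}, which supplies periodic
homomorphisms. The first two subsections do not involve ultraproducts. We fix an integer
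$N$, large enough for the estimates in Proposition~\ref{P.linear}, and put
$\eta=4/\sqrt N$ and $m=6N+1$.

\subsection{Frames}
A \emph{$k$-frame} is a $k$-tuple that extends to a basis of $\bbZ^m$. The group
$\SL_m(\bbZ)$ is transitive on $k$-frames for $k<m$. Several frames are
\emph{independent} if their concatenation is a frame. Given two frames of length at most
$2N$, there is a $2N$-frame that is independent of each of them separately: both lie in a
direct summand of rank at most $4N$, and we take part of a basis of a complement.

\begin{lemma}\label{L.mixing}
Let $F\mapsto\xi(F)$ be an equivariant map from $k$-frames, $k\leq2$, into a unitary
representation of $\SL_m(\bbZ)$. Let $\|\xi\|$ be the common norm of the vectors
$\xi(F)$, and $\xi_0$ their common projection onto the invariant vectors. If
$F_1,\dots,F_N$ are independent, then
\[
\Bigl\|\frac1N\sum_i\xi(F_i)-\xi_0\Bigr\|\leq\eta\|\xi\|,\qquad
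\bigl|\langle\xi(F_1),\xi(F_2)\rangle-\|\xi_0\|^2\bigr|\leq\eta^2\|\xi\|^2 .
\]
\end{lemma}

\begin{proof}
We may assume $\xi_0=0$. By transitivity, $\gamma=\langle\xi(F),\xi(F')\rangle$ is the
same real number for all independent $F,F'$. Let $a$ be the average in the statement. If
$a'$ is a second such average and all $2N$ frames involved are independent, then
$\langle a,a'\rangle=\gamma$ and
$\|a-a'\|^2=2(\|\xi\|^2-\gamma)/N\leq4\|\xi\|^2/N$. For $g\in\SL_m(\bbZ)$ we can compare
$a$ and $ga$ with the same $a'$, and so $\|ga-a\|\leq\eta\|\xi\|$. The closed convex hull
of the orbit of $a$ contains $0$. Hence $\|a\|\leq\eta\|\xi\|$, and
$|\gamma|\leq\eta^2\|\xi\|^2$ follows.
\end{proof}

\subsection{Linear unitaries}
Suppose that $\SL_m(\bbZ)$ acts on an abelian tracial von Neumann algebra $A$, preserving
the trace and fixing only the scalars. Let $b_1,\dots,b_m$ be the standard basis of
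$\bbZ^m$. A unitary $x\in A$ is \emph{admissible} if it is fixed by the stabilizer of
$b_1$. We then write $x_v=g\cdot x$ for $v=gb_1$, and we put
\[
\df(x)=\|x_{v+w}-x_vx_w\|_2,
\]
where $(v,w)$ is any $2$-frame. We call $x$ \emph{linear} if it is admissible and
$\df(x)=0$. The linear unitaries form a group.

\begin{proposition}\label{P.linear}
\begin{enumerate}
\item If $x$ is admissible and $\df(x)\leq\eta$, then there is a linear unitary $y$ with
$\|x-y\|_2\leq4\df(x)$.
\item Distinct linear unitaries are at distance greater than $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat elements of $A$ as functions. Suppose that $\xi$ is an equivariant family as in
Lemma~\ref{L.mixing}, with $|\xi|\leq2$ and $\|\xi\|_2=\e\leq\eta$. Applying that lemma
to $|\xi|^2$, whose invariant part is the scalar $\e^2$, we get
\begin{equation}\label{E.product}
\|\xi(F)\xi(F')\|_2^2\leq\e^4+4\eta^2\e^2\leq5\eta^2\e^2
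\end{equation}
for independent $F,F'$.

(2) Let $x$ be linear with $\e=\|x-1\|_2\leq\eta$, and take $\xi(v)=x_v-1$. For a
$2$-frame $(v,w)$ we have $\xi(v+w)=\xi(v)+\xi(w)+\xi(v)\xi(w)$. Thus
$\e\geq(\sqrt{2-2\eta^2}-\sqrt5\,\eta)\e$, which forces $\e=0$.

(1) Let $\e=\df(x)$. It suffices to find an admissible $y$ with $\|y-x\|_2\leq2\e$ and
$\df(y)\leq\e/2$, for then we can iterate and pass to the limit. Write $a\simeq a'$ if
$\|a-a'\|_2$ is at most an absolute constant times $\sqrt\eta\,\e$. For a $2$-frame
$(v,w)$ put
\[
\omega(v,w)=x_{v+w}\bar x_v\bar x_w=1+\xi(v,w).
\]
The number $c=\tau(\xi(v,w))$ satisfies $c+\bar c=-\e^2\simeq0$. If $F_1,\dots,F_N$ are
independent $2$-frames, and $h_i\in A$ satisfy $|h_i|\leq2$ and $\|h_i\|_2\leq\e$, then
\begin{equation}\label{E.average}
\frac1N\sum_i\xi(F_i)\simeq c,\qquad \frac1N\sum_i\xi(F_i)h_i\simeq0 .
\end{equation}
The first relation is Lemma~\ref{L.mixing}. For the second, expand the square of the norm.
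The diagonal terms contribute at most $4\e^2/N$, and the others at most
$\max_{i\neq j}\|\xi(F_i)\xi(F_j)\|_2\|h_ih_j\|_2\leq2\sqrt5\,\eta\e^2$ by
\eqref{E.product}.

Whenever $W=(w_1,\dots,w_N)$ and $(v,W)$ is a frame, define
\[
y(v,W)=\frac1N\sum_ix_{v+w_i}\bar x_{w_i}.
\]
This is a contraction within $\e$ of $x_v$. The double sums below are split into the $N$
diagonals $j\equiv i+l\pmod N$. Along a diagonal the arguments of each factor $\omega$
are independent $2$-frames, so \eqref{E.average} applies.

If $(v,W,W')$ is a frame, then
\[
y(v,W)\overline{y(v,W')}
=\frac1{N^2}\sum_{i,j}\overline{\omega(v+w_i,w'_j)}\,\omega(v+w'_j,w_i)
\simeq1+\bar c+c\simeq1 .
\]
For $z,z'$ in the closed unit disc, both $1-|z|$ and $|z-z'|$ are at most
$|1-z\bar z'|$. Hence $|y(v,W)|\simeq1$ and $y(v,W)\simeq y(v,W')$. By comparison with a
third frame, the latter holds as soon as $(v,W)$ and $(v,W')$ are frames. So $y(b_1,W)$
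is, up to $\simeq$, equal to all its translates by the stabilizer of $b_1$, and therefore
to its expectation $z$ onto the fixed algebra of this stabilizer. Let $y=z/|z|$, with
$y=1$ where $z=0$. Then $y$ is admissible and $y_v\simeq y(v,W)$ for every frame $(v,W)$.

Now let $(v,v',W,W')$ be a frame, and put
$t_{ij}=x_{v+v'+w_i+w'_j}\bar x_{w_i+w'_j}$. Then
\[
y(v,W)y(v',W')=\frac1{N^2}\sum_{i,j}
\overline{\omega(v+w_i,v'+w'_j)}\,\omega(w_i,w'_j)\,t_{ij}.
\]
Substitute $\omega=1+\xi$ and use \eqref{E.average}, noting that
$\|t_{ij}-x_{v+v'}\|_2=\e$. The result is
\[
y_vy_{v'}\simeq\frac1{N^2}\sum_{i,j}t_{ij}+(\bar c+c)x_{v+v'}\simeq y_{v+v'},
\]
because the average of $t_{ij}$ along each diagonal has the form $y(v+v',W'')$. If $N$ is
large then $y$ is as required.
\end{proof}

\subsection{A pseudofinite group}
Let $P\leq\SL_{m+4}(\bbZ)$ be the group of block upper triangular matrices with diagonal
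blocks in $\SL_m(\bbZ)$, $\SL_3(\bbZ)$ and $\{1\}$, in this order. Then
$P=D\rtimes\SL_m(\bbZ)$, where $D$ consists of the elements whose first diagonal block is
trivial. The matrices $e_{i,m+4}$, $i\leq m$, generate a central subgroup of $D$. We
identify it with $\bbZ^m$, on which $\SL_m(\bbZ)$ acts in the standard way.

The middle block, together with a row above it or the column to its right, generates a
copy of the property~(T) group $\bbZ^3\rtimes\SL_3(\bbZ)$. Every element of $D$ is a
product of boundedly many elements of these $m+1$ subgroups. Hence every affine isometric
action of $D$ on a Hilbert space has bounded orbits, and both $D$ and $P$ have
property~(T).

\begin{proposition}\label{P.column}
If $\pi$ is a representation of $P$ in a matrix ultraproduct $\cM$, then $\pi|_{\bbZ^m}$
extends to a periodic homomorphism $u\colon(\bbZ^*)^m\to U(\cM)$ such that
$\pi(g)u(v)\pi(g)^*=u(gv)$ for all $g\in\SL_m(\bbZ)$ and $v\in(\bbZ^*)^m$.
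\end{proposition}

\begin{proof}
Assume first that $\pi$ is irreducible. Let $A$ be the center of $\pi(D)'\cap\cM$. By
Theorem~\ref{T.ALT} we have $A=[A_\nu]$ with $A_\nu$ abelian. The algebra $A$ contains
$\pi(\bbZ^m)$, and $\SL_m(\bbZ)$ acts on it by conjugation. A fixed element commutes with
$\pi(P)$ and is therefore a scalar. Let $X$ be the group of linear unitaries of $A$; it
contains $\pi(b_1)$.

We claim that $X$ is an ultraproduct of finite sets $X_\nu\subseteq U(A_\nu)$. The set
$X$ is cut out of $U(A)$ by finitely many equations with parameters in
$\pi(\SL_m(\bbZ))$: invariance under generators of the stabilizer of $b_1$, and
$x_{b_1+b_2}=x_{b_1}x_{b_2}$. Let $\varphi(x)$ be the sum of the $2$-norms of the errors
in these equations, and let $\varphi_\nu$ be the corresponding functions on $U(A_\nu)$.
The stabilizer $\bbZ^{m-1}\rtimes\SL_{m-1}(\bbZ)$ has property~(T). So if $\varphi(x)$ is
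small then $x$ is close to an admissible unitary, and by Proposition~\ref{P.linear}(1) to
a linear one. Choose $\delta>0$ such that $\varphi(x)\leq\delta$ implies that $x$ is within
$\eta/8$ of $X$. Then for each $\delta'>0$ the following holds for $\cU$-almost all $\nu$:
every unitary with $\varphi_\nu\leq\delta$ is within $\eta/4$ of one with
$\varphi_\nu\leq\delta'$. Consequently it holds with $\delta'=\delta_\nu$ for some
$\delta_\nu\to0$. Let $X_\nu$ be a maximal $\eta/2$-separated subset of the compact set
$\{\varphi_\nu\leq\delta_\nu\}$. The natural map $\prod_{\cU}X_\nu\to X$ is injective, and
every element of $X$ is within $3\eta/4$ of its range. By Proposition~\ref{P.linear}(2)
it is onto, and the claim is proved.

For almost all $\nu$, the product of any two elements of $X_\nu$ is within $\eta/8$ of a
unique element of $X_\nu$. By \L o\'s's theorem this operation makes almost all $X_\nu$
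into finite groups, with ultraproduct $X$. Represent $\pi(b_1)$ by $x_\nu\in X_\nu$. For
$t=(t_\nu)\in\bbZ^*$ let $x(t)\in X$ be represented by the $t_\nu$-th powers of $x_\nu$,
computed in the groups $X_\nu$. Then
\[
u(t_1,\dots,t_m)=x(t_1)_{b_1}\cdots x(t_m)_{b_m}
\]
is a periodic homomorphism extending $\pi|_{\bbZ^m}$. It is equivariant under each
$e_{ij}\in\SL_m(\bbZ)$ because the unitaries $x(t)$ are linear.

In coordinates, the proposition asks for maps $u_\nu$, factoring through finite quotients,
for which the finitely many errors
\begin{gather*}
\max_{v,w}\|u_\nu(v+w)-u_\nu(v)u_\nu(w)\|_2,\qquad\|u_\nu(b_i)-\pi_\nu(b_i)\|_2,\\
\max_v\|\pi_\nu(e_{ij})u_\nu(v)\pi_\nu(e_{ij})^*-u_\nu(e_{ij}v)\|_2
\end{gather*}
tend to $0$. For general $\pi$, Lemma~\ref{L.pieces} and the irreducible case give such
maps on the blocks in $\cG_\nu$, with uniformly small errors. Take their direct sum, and
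the trivial map on the remaining blocks.
\end{proof}

\section{Lifting}

In this section $n\geq n_0:=m+4$. Recall that the Steinberg group $\St_n(R)$ of a ring $R$
has generators $x_{ij}(t)$, for $i\neq j$ and $t\in R$. Its relations say that
$x_{ij}(t)$ is additive in $t$, that $x_{ab}(t)$ commutes with $x_{ik}(s)$ if $a\neq k$
and $b\neq i$, and that $[x_{ij}(s),x_{jk}(t)]=x_{ik}(st)$ if $i\neq k$. Here
$[g,h]=ghg^{-1}h^{-1}$.

\subsection{Nonstandard elementary matrices}

\begin{proposition}\label{P.Steinberg}
Let $\pi$ be a representation of $\SL_n(\bbZ)$ in a matrix ultraproduct $\cM$. There are
periodic homomorphisms $X_{ij}\colon\bbZ^*\to U(\cM)$, with $X_{ij}(1)=\pi(e_{ij})$, that
satisfy the relations of $\St_n(\bbZ^*)$.
\end{proposition}

\begin{proof}
We write $e_{ij}$ for $\pi(e_{ij})$. For distinct $i,j,k$, Proposition~\ref{P.column} and
a permutation of indices give a periodic extension of $(s,t)\mapsto e_{ik}^se_{jk}^t$ to
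$(\bbZ^*)^2$ that is equivariant under $e_{ij}$ and $e_{ji}$. It is unique by
Lemma~\ref{L.unique}. Proposition~\ref{P.column} also handles any three entries of a
column at once, so the restriction to the first variable does not depend on $j$. Call it
$X_{ik}$. Equivariance says that
\begin{equation}\label{E.equivariant}
[e_{ij},X_{ik}(t)]=1,\qquad[e_{ij},X_{jk}(t)]=X_{ik}(t).
\end{equation}
Uniqueness gives us a test for commutation:
\begin{itemize}
\item[$(*)$] a unitary that commutes with $e_{ik},e_{jk},e_{ij},e_{ji}$, for some
$j\notin\{i,k\}$, commutes with every $X_{ik}(s)$.
\end{itemize}

Suppose that $a\neq k$ and $b\neq i$. Then $e_{ab}$ commutes with $X_{ik}(s)$. If $a\neq i$
this follows from $(*)$ with $j\notin\{a,b,i,k\}$, and if $a=i$ it is either trivial or
part of \eqref{E.equivariant}. Knowing this for all indices, we can apply $(*)$ to the
unitary $X_{ab}(t)$, with the same $j$, and find that it commutes with $X_{ik}(s)$ when
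$a\neq i$. In the remaining case, $a=i$ and $b\neq k$, choose a new index $l$. Then
$X_{ib}(t)=[e_{il},X_{lb}(t)]$, and both entries commute with $X_{ik}(s)$.

For the last relation fix distinct $i,j,k,l$ and $t\in\bbZ^*$, and put $w=X_{jk}(t)$. For
$v\in(\bbZ^*)^2$ let $u_j(v)=X_{ij}(v_1)X_{lj}(v_2)$, and define $u_k$ similarly. The maps
\[
v\mapsto wu_j(v)w^*\qquad\text{and}\qquad v\mapsto u_k(-tv)u_j(v)
\]
are periodic homomorphisms. Both are equivariant under $e_{il}$ and $e_{li}$, since these
commute with $w$. They agree on $\bbZ^2$ by \eqref{E.equivariant}, so they are equal by
Lemma~\ref{L.unique}. Evaluating at $(s,0)$ gives $[X_{ij}(s),w]=X_{ik}(st)$.
\end{proof}

\subsection{The lifting theorem}
We need three classical facts. For a commutative ring $R$ and $n\geq4$, the kernel of
$\St_n(R)\to\SL_n(R)$ is central \cite{vdK}. For $R=\bbZ$ it has order two
\cite[\S10]{Mil}. For $n\geq5$ the group $\St_n(\bbZ)$ is perfect and all of its central
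extensions split \cite[Theorem~5.10]{Mil}.

\begin{theorem}\label{T.lift}
For $n\geq n_0$, every representation of $\SL_n(\bbZ)$ or of $\PSL_n(\bbZ)$ in a matrix
ultraproduct lifts.
\end{theorem}

\begin{proof}
Let $\pi$ be a representation of $\SL_n(\bbZ)$. By Lemma~\ref{L.pieces} we may assume that
it is irreducible: the relative increase in dimension and the squared errors on the
generators are averaged when we take direct sums.

Take $X_{ij}$ as in Proposition~\ref{P.Steinberg}, and let $q_\nu\geq2$ be a common period
of their $\nu$-th coordinates. We obtain a representation of $\St_n(R)$, where
$R=\prod_{\cU}\bbZ/q_\nu\bbZ$. The kernel of $\St_n(R)\to\SL_n(R)$ is central, so by
irreducibility it acts by scalars.

Put $Q_\nu=\SL_n(\bbZ/q_\nu\bbZ)$. By row reduction and the Chinese remainder theorem,
each $g\in Q_\nu$ is a product of elementary matrices whose number is bounded in terms of
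$n$. Fix such a factorization, and let $f_\nu(g)\in U(d_\nu)$ be the corresponding product
of values of the $\nu$-th coordinates of the $X_{ij}$. For any sequences
$g_\nu,h_\nu\in Q_\nu$, the bound on the length shows that
$f_\nu(g_\nu)f_\nu(h_\nu)f_\nu(g_\nu h_\nu)^*$ represents the image of an element of the
above kernel. Hence there are functions $c_\nu\colon Q_\nu^2\to\bbT$ with
\[
\max_{g,h}\|f_\nu(g)f_\nu(h)-c_\nu(g,h)f_\nu(gh)\|_2\to0 .
\]
By associativity the coboundary of $c_\nu$ is $\exp(i\beta_\nu)$, where $\beta_\nu$ is
real and tends to $0$ uniformly. For almost all $\nu$, $\beta_\nu$ is therefore a real
$3$-cocycle. Averaging over one variable expresses it as the coboundary of a real cochain
of no larger supremum norm. After correcting $c_\nu$ by this cochain we may assume that
$c_\nu$ is a cocycle. After multiplying the $f_\nu(g)$ by scalars we may also assume that
it takes values in a finite subgroup of $\bbT$.

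Now $c_\nu$ defines a finite central extension $\tilde Q_\nu$ of $Q_\nu$, and
Theorem~\ref{T.GH} applies to the maps $(z,g)\mapsto zf_\nu(g)$ on $\tilde Q_\nu$. The
homomorphism $\St_n(\bbZ)\to Q_\nu$ lifts to $\tilde Q_\nu$. We thus get representations
$\rho_\nu$ of $\St_n(\bbZ)$, with finite image and of dimension $(1+o(1))d_\nu$, whose
ultraproduct agrees with $\pi$ up to scalars. These scalars form a character of
$\St_n(\bbZ)$, so they equal $1$.

The central involution generating the kernel of $\St_n(\bbZ)\to\SL_n(\bbZ)$ is trivial in
the ultraproduct. Its $(-1)$-eigenspace under $\rho_\nu$ is thus an invariant subspace of
dimension $o(d_\nu)$, and on it we replace $\rho_\nu$ by the trivial representation. This
lifts $\pi$. If $\pi$ factors through $\PSL_n(\bbZ)$ we treat the center of $\SL_n(\bbZ)$
in the same way.
\end{proof}

In $\cR$ no enlargement is needed.

\begin{corollary}\label{C.R}
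Let $n\geq n_0$, and let each $N_\nu$ be isomorphic to $\cR$ or to $\cR^{\cU}$. Then every
homomorphism $\PSL_n(\bbZ)\to U(\prod_{\cU}N_\nu)$ is induced by homomorphisms into
$U(N_\nu)$.
\end{corollary}

\begin{proof}
Suppose first that $N_\nu=\cR$. The range lies in an ultraproduct of unital matrix
subalgebras, say $\cR=M_{d_\nu}(\bbC)\otimes\cR_\nu$. Take $\rho_\nu$ of dimension
$d'_\nu$ from Theorem~\ref{T.lift}, and projections $p_\nu\in\cR_\nu$ of trace
$d_\nu/d'_\nu$. In the factor $M_{d'_\nu}(\bbC)\otimes\cR_\nu$, the support of
$\rho_\nu\otimes p_\nu$ and the unit of the corner $\cR$ have the same trace, which tends
to $1$. They are conjugate by unitaries tending to $1$ in $2$-norm, and conjugating
$\rho_\nu\otimes p_\nu$ gives the lift.

Fix a finite presentation of the group. We have shown that for every $\e>0$ there is
$\delta>0$ such that unitaries in $\cR$ satisfying the relations up to less than $\delta$
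are within $\e$ of an exact solution. This statement passes to $\cR^{\cU}$, and the
general case follows.
\end{proof}

\section{Representation growth}

This section is independent of the previous ones, and it is needed only for part (1) of
Theorem~\ref{T.main}. Write $\Irr(G)$ for the set of equivalence classes of
finite-dimensional irreducible unitary representations of $G$, continuous if $G$ is
profinite, and put
\[
Z(G)=\sum_{\sigma\in\Irr(G)}\frac1{\dim\sigma}.
\]

\begin{theorem}\label{T.growth}
$Z(\SL_3(\bbZ))=\infty$, while $Z(\SL_n(\bbZ))<\infty$ for all sufficiently large $n$.
\end{theorem}

The first assertion is well known. The convergence of $\sum(\dim\sigma)^{-s}$ for $s>2$
follows from work of Aizenbud--Avni and Budur (see \cite{Bud}). Our proof uses the
reductions of centralizers modulo $p$, essentially the `shadows' of \cite{AKOV}.

In this section $n$ is large, $[a,b]=ab-ba$, and $C$ denotes constants depending only on
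$n$. We count points by a standard consequence of B\'ezout's inequality. If an affine
variety over $\overline{\bbF}_p$ is defined by equations whose degrees and number of
variables are bounded in terms of $n$, then its components of dimension at most $d$
contain at most $Cp^d$ rational points.

\subsection{Subalgebras of matrix algebras}

\begin{lemma}\label{L.ab}
There is an absolute constant $c$ such that, over any field, a unital subalgebra
$K\subseteq M_n$ of codimension $r\geq2n-2$ satisfies $\dim K/[K,K]\leq r/2-n+c$.
\end{lemma}

\begin{proof}
Give the matrix unit $E_{ij}$ degree $2^i-2^j$. The components of top degree of the
elements of $K$ span a unital subalgebra of the same dimension, whose commutator space has
dimension at most $\dim[K,K]$. So we may assume that $K$ is spanned by diagonal matrices
and matrix units. Let $i\preceq j$ if $i=j$ or $E_{ij}\in K$. This is a preorder. Let $b$
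be the number of its equivalence classes, $u$ the number of singleton classes, and $s$ the
number of unordered pairs of incomparable singletons. Counting missing matrix units gives
\[
r\geq n(b-1)/2,\qquad r\geq u(u-1)/2+s .
\]
The diagonal contributes at most $b$ to $\dim K/[K,K]$. If the class of $i$ is not a
singleton then $E_{ii}\in K$, so the off-diagonal units of $K$ in row or column $i$ are
commutators. So is $E_{ij}$ if $i\prec l\prec j$ for some $l$. Hence
$\dim K/[K,K]\leq b+h$, where $h$ is the number of covering pairs in the poset of
singletons.

The covering graph has no triangles, so $h\leq u^2/4$ by Mantel's theorem. The upper covers
of a point are pairwise incomparable, so $h\leq u(1+\sqrt{2s})$. Using the first bound if
$s\geq u^2/50$ and the second otherwise, we get $h\leq0.49(u^2/2+s)+u$. Therefore
\[
\dim K/[K,K]\leq0.49r+3b\leq0.495r+3
\]
for $n\geq1200$. This suffices if $r\geq200n$. Otherwise $b\leq401$, so $b+h$ is bounded
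by an absolute constant, while $r/2-n\geq-1$.
\end{proof}

Let $\cl(H)$ be the number of conjugacy classes of a finite group $H$.

\begin{lemma}\label{L.classes}
Let $K\subseteq M_n(\bbF_p)$ be a unital subalgebra of codimension $r\geq2n-2$, and let
$H=K\cap\SL_n(\bbF_p)$. Then $\cl(H)\leq Cp^{r/2+n-\sqrt n/2}$ and
$[\SL_n(\bbF_p):H]\geq p^r/C$.
\end{lemma}

\begin{proof}
We have $4^{-n}|K|\leq|K^\times|\leq|K|$, and the homomorphism
$H\times\bbF_p^\times\to K^\times$ has kernel and cokernel of order at most $n$. This gives
the second assertion and reduces the first to the same bound for $K^\times$. The number of
commuting pairs in $K^\times$ is $\cl(K^\times)|K^\times|$. So we extend scalars to
$\overline{\bbF}_p$ and show that the variety of commuting pairs $(a,a')$ in $K^\times$
has dimension at most $\dim K+r/2+n-\sqrt n/2$.

Fix the shape of the Jordan form of $a$. Suppose it has $e$ distinct eigenvalues, and that
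the conjugacy class $O$ of $a$ in $\GL_n$ has dimension $o$. If $e>n-\sqrt n/2$, then the
centralizer of $a$ has dimension at most $(n-e+1)^2+e\leq5n/4+\sqrt n+1$, which is less
than $r/2+n-\sqrt n/2$. We may thus assume $e\leq n-\sqrt n/2$.

Choose a composition series of $\overline{\bbF}_p^{\,n}$ as a $K$-module. Its stabilizer
is a parabolic subgroup containing $K^\times$. Let $L$ be the image of $K^\times$ in the
Levi quotient; it is the unit group of the semisimple quotient of $K$. For fixed $O$ the
image $\bar a$ of $a$ lies in one of finitely many conjugacy classes of $L$. Fix one, of
dimension $o'$. The class of $\bar a$ in the full Levi quotient has some dimension
$o''\geq o'$. By \cite[Proposition~1.2(a)]{Lus}, the elements of $O$ in the parabolic
subgroup with image $\bar a$ form a variety of dimension at most $(o-o'')/2$. Allowing the
eigenvalues to vary, $a$ ranges over a set of dimension at most $e+(o+o')/2$. Its
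centralizer in $K^\times$ has dimension at most $n^2-o$ and at most $\dim K-o'$, hence at
most the mean of the two. The sum of these bounds is $e+\dim K+r/2$, as required.
\end{proof}

\subsection{Matrices modulo prime powers}
For $x\in M_n(\bbZ_p)$ and $j\geq0$, let $K_j\subseteq M_n(\bbF_p)$ be the reduction of
$\{a:[x,a]\equiv0\bmod p^j\}$. It is a unital subalgebra that depends only on $x$ modulo
$p^j$. Let $r_j$ be its codimension, and put $|x|_k=p^{r_1+\dots+r_k}$. If $x$ is not
scalar modulo $p$, then $2n-2\leq r_1\leq r_2\leq\dots\leq n^2$.

In a suitable basis the alternating form $\Tr(x[a,b])$ on $M_n(\bbZ_p)$ is the orthogonal
sum of a zero form and of standard planes scaled by powers $p^l$. Then $K_j$ is spanned by
the zero part and the planes with $l\geq j$. This shows that $|x|_k$ is the index of the
radical of the form modulo $p^k$. It also shows that $p^{-j}\Tr(x[a,b])$ induces an
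$\bbF_p$-valued form on $K_j$ whose radical is $K_{j+1}$.

\begin{lemma}\label{L.sum}
Let $S_k$ be the sum of $|x|_k^{-3/2}$ over all $x\in M_n(\bbZ/p^k\bbZ)$ that are not
scalar modulo $p$. Then $S_k\leq(Cp^{c-n})^k$. Moreover $\sum_kS_k<\infty$ for every prime
$p$.
\end{lemma}

\begin{proof}
Fix $x$ modulo $p^j$ and consider its lifts $x+p^jy$, with $y\in M_n(\bbF_p)$. The
associated forms on $K_j$ are $\omega_y(a,b)=\omega_0(a,b)+\Tr(y[a,b])$. Fix $r\geq2n-2$.
The lifts with $r_{j+1}=r$ are the points of rank exactly $r-r_j$ on the variety defined
by the vanishing of the minors of $\omega_y$ of size $r-r_j+1$. At such a point, a tangent
vector $y'$ must be such that $\Tr(y'[a,b])$ vanishes on the radical $K_{j+1}$. By
Lemma~\ref{L.ab} the tangent space has dimension at most
\[
n^2-\dim[K_{j+1},K_{j+1}]\leq3r/2-n+c .
\]
So there are at most $Cp^{3r/2-n+c}$ such lifts, and each multiplies the weight by
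$p^{-3r/2}$. Summing over $r$ and inducting on $j$ proves the first assertion.

The lifts with $r_{j+1}=r_j$ form an affine subspace, if there are any, so for them we may
take $C=1$. There are at most $n^2$ steps with $r_{j+1}>r_j$. Hence
$S_k\leq C(k+1)^{n^2}p^{(c-n)k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.growth}]
The group $\SL_3(\bbF_p)$ has order less than $p^8$, and its elements have $p^2$ distinct
characteristic polynomials. By H\"older's inequality its nontrivial irreducible
representations contribute at least $(p^2-1)^{3/2}/p^4$ to $Z(\SL_3(\bbZ))$. The sum of
these numbers over all primes diverges.

For $n\geq3$ the finite-dimensional unitary representations of $\SL_n(\bbZ)$ factor
through congruence quotients (see \cite{Bek}), so
$Z(\SL_n(\bbZ))=\prod_pZ(\SL_n(\bbZ_p))$. Let $G=\SL_n(\bbZ_p)$ and
$G^l=\exp(p^l\mathfrak{sl}_n(\bbZ_p))$. We use the orbit method (\cite{Jai}, \cite{BS}).
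If $l$ is large, or if $l=1$ and $p$ is large, it gives a $G$-equivariant bijection
between $\Irr(G^l)$ and the $G^l$-orbits of characters of $p^l\mathfrak{sl}_n(\bbZ_p)$.
The square of the dimension equals the size of the orbit, which is the index of the
radical of the associated alternating form. A character of order $p^k>1$ has the form
$p^la\mapsto\exp(2\pi i\Tr(xa)/p^k)$, with $x$ as in Lemma~\ref{L.sum}. For fixed $p$ and
$l$ the size of its orbit is $|x|_k$ up to a bounded factor. Hence $Z(G^l)$ is finite, and
so is $Z(G)$.

It remains to show that $Z(G)\leq1+Cp^{-2}$ for large $p$. The group $\SL_n(\bbF_p)$ has
at most $Cp^{n-1}$ irreducible representations. By \cite[Theorem~3.1]{TZ} the nontrivial
ones have dimension at least $p^{n-1}/C$, and all but at most $p$ of them have dimension
at least $p^{2n-4}/C$. So $Z(G/G^1)\leq1+Cp^{3-n}$.

Every other irreducible representation of $G$ lies over some nontrivial
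$\theta\in\Irr(G^1)$. Since $p\nmid n$, we may identify the characters of order $p^k$ with
the matrices $x$ of trace zero. The representation $\theta$ corresponding to $x$ has
dimension $|x|_{k-1}^{1/2}$. Its inertia group, modulo $G^1$, is
$H=K_k\cap\SL_n(\bbF_p)$; here we use that a determinant in $1+p\bbZ_p$ can be corrected by
a scalar. Let $I=[\SL_n(\bbF_p):H]$. The $G$-orbit of $x$ has $|x|_{k-1}I$ elements. By
Clifford theory at most $\cl(H)$ irreducible representations lie over $\theta$, each of
dimension at least $|x|_{k-1}^{1/2}I$. Lemmas~\ref{L.classes} and \ref{L.sum} now give
\[
Z(G)-Z(G/G^1)\leq\sum_{k\geq1}\sum_x\frac{\cl(H)}{|x|_{k-1}^{3/2}I^2}
\leq Cp^{n-\sqrt n/2}\sum_{k\geq1}S_k\leq Cp^{c-\sqrt n/2},
\]
and this is at most $Cp^{-2}$ because $n$ is large.
\end{proof}

\section{Nonisomorphic factors, the fundamental group, and primeness}

We now return to II$_1$ factors. For $l\geq3$ put $\Gamma_l=\PSL_l(\bbZ)$, so that
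$\Gamma_3=\SL_3(\bbZ)$. The amplification of a II$_1$ factor $M$ by $t>0$ is denoted
$M^t$, and the \emph{fundamental group} of $M$ is $\{t:M^t\cong M\}$.

By Bekka's theorem \cite{Bek}, an extremal trace on $\Gamma_l$ is either the regular trace
or the normalized character of an element of $\Irr(\Gamma_l)$. Thus a representation of
$\Gamma_l$ in a tracial von Neumann algebra generates the direct sum of countably many
matrix algebras and of at most one canonical copy of $L(\Gamma_l)$.

\subsection{Counting embeddings}
By property~(T) the set $\Irr(\Gamma_l)$ has finitely many elements of each dimension.
Enumerate it as $(\sigma_\nu)$, without repetitions. For every $\cU$, spectral gap and
Schur's lemma show that the ultraproduct $\sigma_{\cU}$ is irreducible. Its range
therefore generates an infinite-dimensional factor, and by Bekka's theorem
$\sigma_{\cU}$ extends to an embedding of $L(\Gamma_l)$ with trivial relative commutant.

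\begin{proposition}\label{P.count}
Suppose that $l\geq3$, $n\geq n_0$ and $L(\Gamma_n)\cong L(\Gamma_l)^t$. Then there is an
injection $\Theta$ from a cofinite subset of $\Irr(\Gamma_l)$ into $\Irr(\Gamma_n)$ such
that $\dim\Theta(\sigma)/\dim\sigma\to t$ as $\dim\sigma\to\infty$.
\end{proposition}

\begin{proof}
Identify $L(\Gamma_n)$ with $pMp$, where $M=M_k(L(\Gamma_l))$ and $\tau(p)=t/k$. Apply
$\sigma_\nu$ and $\sigma_{\cU}$ to matrices entrywise. For $a\in M$ there is a single
bounded sequence that represents $\sigma_{\cU}(a)$ for every $\cU$. Indeed, by Kaplansky's
density theorem $a$ is the $2$-norm limit of the image of a bounded sequence $a_j$ in
$M_k(C^*(\Gamma_l))$, and we can take $\sigma_\nu(a_{j(\nu)})$ with $j(\nu)$ tending to
infinity slowly enough. By functional calculus we obtain projections $p_\nu$ and maps
$\pi_\nu$ from $\Gamma_n$ into the unitary groups of the corners cut out by $p_\nu$, which
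induce the restriction of $\sigma_{\cU}$ to $\Gamma_n\subseteq pMp$ for every $\cU$.

For any inclusion $M\subseteq\cM$ we have
\begin{equation}\label{E.corner}
(pMp)'\cap p\cM p=(M'\cap\cM)p .
\end{equation}
So these representations of $\Gamma_n$ are irreducible. They lift by
Theorem~\ref{T.lift}. By irreducibility the lifts have irreducible summands of relative
dimension tending to $1$, since otherwise they would commute with projections of trace
bounded away from $0$ and $1$. All this holds for every $\cU$. We can therefore choose
$\Theta(\sigma_\nu)\in\Irr(\Gamma_n)$ such that, as $\nu\to\infty$ in the ordinary sense,
$\dim\Theta(\sigma_\nu)/\operatorname{rank}p_\nu\to1$ and, in suitable bases, the $2$-norm
distance between $\Theta(\sigma_\nu)$ and $\pi_\nu$ on the generators tends to $0$. The
assertion about dimensions follows.

If $\Theta$ is not injective on any cofinite set, there are indices $\alpha(i)\neq\beta(i)$,
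both tending to infinity, with
$\Theta(\sigma_{\alpha(i)})=\Theta(\sigma_{\beta(i)})$. Consider the embedding
$M\subseteq\cM$ induced by $\sigma_{\alpha(i)}\oplus\sigma_{\beta(i)}$. The two summands
have trace $1/2$, and by spectral gap and Schur's lemma their projections span
$M'\cap\cM$. However, the identification of $\Theta(\sigma_{\alpha(i)})$ with
$\Theta(\sigma_{\beta(i)})$ gives a nonzero off-diagonal element of $(pMp)'\cap p\cM p$.
This contradicts \eqref{E.corner}.
\end{proof}

\subsection{The main theorem}
We use property~(T) for a II$_1$ factor in the following form (\cite{CJ},
\cite[\S4]{Pop}). If normal, subunital, subtracial, completely positive maps converge to
the identity pointwise in $2$-norm, then they converge uniformly on the unit ball. The
factors $L(\Gamma_n)$ have this property. It passes from $P\bar\otimes Q$ to $P$, as one
sees by tensoring the maps with the identity of $Q$.

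\begin{theorem}\label{T.main}
For all sufficiently large $n$ the factor $M=L(\PSL_n(\bbZ))$ has the following
properties.
\begin{enumerate}
\item $M$ is not isomorphic to $L(\SL_3(\bbZ))^t$ for any $t>0$.
\item The fundamental group of $M$ is $\{1\}$.
\item $M$ is prime.
\end{enumerate}
Parts (2) and (3) hold for all $n\geq n_0$.
\end{theorem}

\begin{proof}
(1) Given an isomorphism, Proposition~\ref{P.count} and $Z(\Gamma_3)=\infty$ would imply
$Z(\Gamma_n)=\infty$. This contradicts Theorem~\ref{T.growth}.

(2) Otherwise $M\cong M^t$ for some $t<1$. Fix $t<t'<1$, and let $R(y)$ be the number of
elements of $\Irr(\Gamma_n)$ of dimension at most $y$. By Proposition~\ref{P.count} the
difference $R(y)-R(t'y)$ is bounded, and so $R(y)=O(\log y)$. But the simple quotients
$\PSL_n(\bbF_p)$ show that $R(y^{n^2})$ is at least the number of primes $p\leq y$, a
contradiction.

(3) Suppose that $M=P\bar\otimes Q$ with $P$ and $Q$ of type II$_1$. Since $M$ embeds into
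a matrix ultraproduct, we can choose embeddings $P\subseteq\prod_{\cU}A_\nu$, with $A_\nu$
matrix algebras, and $Q\subseteq\cR^{\cU}$. Let $N_\nu=A_\nu\otimes\cR^{\cU}$, which is
isomorphic to $\cR^{\cU}$. We get an embedding $M\subseteq\prod_{\cU}N_\nu$ in which $Q$ is
represented by constant sequences. By Corollary~\ref{C.R}, its restriction to $\Gamma_n$
is induced by homomorphisms $\rho_\nu\colon\Gamma_n\to U(N_\nu)$. Let $B_\nu$ be the von
Neumann algebra generated by the range of $\rho_\nu$, and let $z_\nu\in B_\nu$ be the sum
of the units of its matrix summands.

We first show that $\tau(z_\nu)\to0$. Since $Q\subseteq\prod_{\cU}B_\nu$, the maps
$E_QE_{B_\nu}$ converge to the identity on $Q$ pointwise, hence uniformly on the unit
ball. Let $v\in Q$ be a Haar unitary. Then $\inf_j\|E_{B_\nu}(v^j)\|_2\to1$. For fixed
$\nu$, the powers $v^j$ tend to $0$ weakly and the unit ball of $B_\nu z_\nu$ is compact in
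$2$-norm, so $\|z_\nu E_{B_\nu}(v^j)\|_2\to0$ as $j\to\infty$. Thus
$\inf_j\|E_{B_\nu}(v^j)\|_2^2\leq1-\tau(z_\nu)$, which proves the claim.

By Bekka's theorem $g\mapsto\rho_\nu(g)(1-z_\nu)$ extends to a normal *-homomorphism
$\psi_\nu\colon M\to N_\nu$. By the claim these maps induce our embedding on $\Gamma_n$,
and therefore on all of $M$. Let $\psi_\nu^*\colon N_\nu\to M$ be the adjoint with respect
to the traces. The maps $\phi_\nu=E_P\psi_\nu^*E_{A_\nu}\psi_\nu$ on $P$ are normal,
subunital, subtracial and completely positive. For $a\in P$ we have
\[
\langle\phi_\nu(a),a\rangle=\|E_{A_\nu}\psi_\nu(a)\|_2^2\to\|a\|_2^2,
\]
so they converge to the identity pointwise, hence uniformly on the unit ball. This is
impossible, because they have finite rank and $P$ contains a Haar unitary.
\end{proof}

\section{Concluding Remarks}

We end with two more consequences of the lifting theorem and with two questions that our
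arguments do not settle.

\subsection{Embeddings into $\cR^{\cU}$}
Jung proved that $\cR$ is the only separable II$_1$ factor with exactly one embedding into
$\cR^{\cU}$ up to unitary conjugacy \cite{Jung}. For $n\geq n_0$ we can list all embeddings
of $L(\Gamma_n)$. By the proof of Corollary~\ref{C.R}, each is induced by representations
$\rho_\nu$ in $\cR$ with finite image. Let $\mu_\nu$ be the probability measure on
$\Irr(\Gamma_n)$ given by the traces of the isotypic projections of $\rho_\nu$. Two
embeddings are unitarily conjugate if and only if $\|\mu_\nu-\mu'_\nu\|_1\to0$. Indeed,
this condition says that $\rho_\nu$ and $\rho'_\nu$ have equivalent subrepresentations of
trace tending to $1$, and by property~(T) a unitary that almost intertwines them is close
to an exact intertwiner.

\subsection{Permutations}
Let $d_H$ be the normalized Hamming metric on $\Sym(d)$. We regard $\Sym(d)$ as a subgroup
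of $\Sym(d')$ for $d\leq d'$.

\begin{corollary}\label{C.perm}
Let $n\geq n_0$, and suppose that $\pi_\nu\colon\SL_n(\bbZ)\to\Sym(d_\nu)$ satisfy
$d_H(\pi_\nu(gh),\pi_\nu(g)\pi_\nu(h))\to0$ for all $g,h$. Then there are homomorphisms
$\pi'_\nu$ into $\Sym(d'_\nu)$, with $d'_\nu\geq d_\nu$ and $d'_\nu/d_\nu\to1$, such that
$d_H(\pi_\nu(g),\pi'_\nu(g))\to0$ for all $g$.
\end{corollary}

\begin{proof}
View permutations as matrices, and take a lift $\rho_\nu$ from Theorem~\ref{T.lift}. After
adding fixed points, $\pi_\nu$ and $\rho_\nu$ have the same dimension $d$. The unit vector
$\zeta=d^{-1/2}\sum_i\delta_i\otimes\delta_i\otimes\delta_i$ is fixed by
$w\otimes w\otimes\bar w$ for every permutation matrix $w$, and a matrix $a$ acting on one
leg sends it to a vector of norm $\|a\|_2$. So $\zeta$ is asymptotically invariant under
$\rho_\nu\otimes\rho_\nu\otimes\bar\rho_\nu$, and by property~(T) this holds uniformly on
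the group. That is, $d^{-1}\sum_{i,j}|w_{ij}|^2\operatorname{Re}w_{ij}\to1$ uniformly for
$w$ in the range of $\rho_\nu$. By Birkhoff's theorem $(|w_{ij}|^2)$ is an average of
permutation matrices, so each such $w$ is uniformly close in $2$-norm to a permutation
matrix. We obtain maps from the finite groups $\rho_\nu(\SL_n(\bbZ))$ to $\Sym(d)$ that are
uniformly asymptotically multiplicative. By the theorem of Becker and Chapman \cite{BC},
such maps are uniformly close to actions on $(1+o(1))d$ points.
\end{proof}

\subsection{Other ranks}
Proposition~\ref{P.count} shows that for $n\geq n_0$ the abscissa of convergence of
$\sum_{\sigma\in\Irr(\Gamma_n)}(\dim\sigma)^{-s}$ is an isomorphism invariant among the
factors $L(\Gamma_n)$. We do not know its value, and we cannot distinguish two large ranks
from one another.

\begin{question}
Are the factors $L(\PSL_n(\bbZ))$ pairwise nonisomorphic? Do they have distinct theories in
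the logic of \cite{FHS}?
\end{question}

We made no attempt to optimize $n_0$, which is large because of Lemma~\ref{L.mixing}.

\begin{question}
For which $n\geq3$ does Theorem~\ref{T.lift} hold?
\end{question}

\begin{thebibliography}{99}

\bibitem{ALT} V. Alekseev, J. Liu and A. Thom, \emph{Spectral gap, internality of relative
commutants, and non-hyperlinear groups}, arXiv:2609.37761.

\bibitem{AT} V. Alekseev and A. Thom, \emph{The metric theory of tracial matrix algebras
does not converge}, arXiv:2611.22822.

\bibitem{AG} H. Ando and I. Goldbring, \emph{Matrix ultraproducts have trivial fundamental
group}, arXiv:2611.18328.

\bibitem{AKOV} N. Avni, B. Klopsch, U. Onn and C. Voll, \emph{Similarity classes of
integral $\mathfrak p$-adic matrices and representation zeta functions of groups of type
$A_2$}, Proc. Lond. Math. Soc. \textbf{112} (2016).

\bibitem{BC} O. Becker and M. Chapman, \emph{Stability of approximate group actions:
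uniform and probabilistic}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem{BL} O. Becker and A. Lubotzky, \emph{Group stability and Property (T)}, J. Funct.
Anal. \textbf{278} (2020).

\bibitem{Bek} B. Bekka, \emph{Operator-algebraic superrigidity for $\SL_n(\bbZ)$,
$n\geq3$}, Invent. Math. \textbf{169} (2007).

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)},
Cambridge University Press, 2008.

\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld, \emph{Self-testing/correcting with
applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993).

\bibitem{BB} L. Bowen and P. Burton, \emph{Flexible stability and nonsoficity}, Trans.
Amer. Math. Soc. \textbf{373} (2020).

\bibitem{BS} M. Boyarchenko and M. Sabitova, \emph{The orbit method for profinite groups
and a $p$-adic analogue of Brown's theorem}, Israel J. Math. \textbf{165} (2008).

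\bibitem{Bud} N. Budur, \emph{Rational singularities, quiver moment maps, and
representations of surface groups}, Int. Math. Res. Not. (2021).

\bibitem{BOT} M. Burger, N. Ozawa and A. Thom, \emph{On Ulam stability}, Israel J. Math.
\textbf{193} (2013).

\bibitem{CDHK} I. Chifan, S. Das, C. Houdayer and K. Khan, \emph{Examples of property (T)
II$_1$ factors with trivial fundamental group}, Amer. J. Math. \textbf{146} (2024).

\bibitem{CIOS} I. Chifan, A. Ioana, D. Osin and B. Sun, \emph{Wreath-like products of
groups and their von Neumann algebras I: W*-superrigidity}, Ann. of Math. \textbf{198}
(2023).

\bibitem{Co80} A. Connes, \emph{A factor of type II$_1$ with countable fundamental group},
J. Operator Theory \textbf{4} (1980).

\bibitem{Co94} A. Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

\bibitem{CJ} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull.
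London Math. Soc. \textbf{17} (1985).

\bibitem{CH} M. Cowling and U. Haagerup, \emph{Completely bounded multipliers of the
Fourier algebra of a simple Lie group of real rank one}, Invent. Math. \textbf{96} (1989).

\bibitem{Dog} A. Dogon, \emph{Flexible Hilbert--Schmidt stability versus hyperlinearity
for property (T) groups}, Math. Z. \textbf{305} (2023).

\bibitem{FHS} I. Farah, B. Hart and D. Sherman, \emph{Model theory of operator algebras
II: Model theory}, Israel J. Math. \textbf{201} (2014).

\bibitem{GH} W. T. Gowers and O. Hatami, \emph{Inverse and stability theorems for
approximate representations of finite groups}, Sb. Math. \textbf{208} (2017).

\bibitem{Jai} A. Jaikin-Zapirain, \emph{Zeta function of representations of compact
$p$-adic analytic groups}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem{Jung} K. Jung, \emph{Amenability, tubularity, and embeddings into
$\mathcal R^\omega$}, Math. Ann. \textbf{338} (2007).

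\bibitem{JS} K. Jung and D. Shlyakhtenko, \emph{Any generating set of an arbitrary
property T von Neumann algebra has free entropy dimension $\leq1$}, J. Noncommut. Geom.
\textbf{1} (2007).

\bibitem{vdK} W. van der Kallen, \emph{Another presentation for Steinberg groups}, Indag.
Math. \textbf{39} (1977).

\bibitem{KT} G. Kun and A. Thom, \emph{Inapproximability of actions and Kazhdan's property
(T)}, arXiv:1901.03963.

\bibitem{Lus} G. Lusztig, \emph{Intersection cohomology complexes on a reductive group},
Invent. Math. \textbf{75} (1984).

\bibitem{Mil} J. Milnor, \emph{Introduction to algebraic K-theory}, Princeton University
Press, 1971.

\bibitem{Pop} S. Popa, \emph{On a class of type II$_1$ factors with Betti numbers
invariants}, Ann. of Math. \textbf{163} (2006).

\bibitem{TZ} P. H. Tiep and A. E. Zalesskii, \emph{Minimal characters of the finite
classical groups}, Comm. Algebra \textbf{24} (1996).

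\end{thebibliography}

\end{document}
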